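\documentclass[11pt,reqno]{amsart}
\usepackage[scale=0.8,letterpaper]{geometry}
\usepackage{amssymb,mathrsfs,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Curve}{\mathscr{C}}
\newcommand{\Kurve}{\mathscr{K}}
\newcommand{\Open}{\mathscr{O}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\ceq}{\coloneqq}
\newcommand{\ol}{\overline}
\newcommand{\thv}{\theta_{\mathrm v}}

\begin{document}

\title[Corners, droplets, and overturning]{Corners, droplets, and overturning for vortex-carrying solitary gravity waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

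\begin{abstract}
We determine the possible ends of the global curve of solitary gravity waves with a submerged point vortex constructed by Chen, Varholm, Walsh, and Wheeler. For every supercritical Froude number $F$, the circulation is bounded along this curve. The curve is a closed loop, or it approaches an extreme wave with a $120^\circ$ corner, or it carries the vortex into a vanishing circular droplet resting on the free surface. Each of the three possibilities occurs for an explicit interval of Froude numbers. For all $F\ge 8$ the curve contains overhanging waves. A second continuation argument gives overhanging waves for every $F>1$, as well as waves that are both overhanging and extreme.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An irrotational solitary water wave has a surface that is a graph, and the classical family of such waves ends in a wave with a stagnation point and a corner at its crest. A vortex traveling with the wave allows many more shapes. Global bifurcation theory can produce large families of rotational waves, but it usually leaves a list of alternatives for their limiting behavior and does not say which one takes place.

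Chen, Varholm, Walsh, and Wheeler~\cite{CVWW} constructed such a family $\Curve$ of solitary gravity waves carrying a point vortex, for each supercritical Froude number. They proved that $\Curve$ is a closed loop, or the conformal parameterization of the fluid degenerates, or the circulation is unbounded. Their computations suggested corners at moderate Froude numbers and overturning at larger ones.

In this paper we exclude unbounded circulation and identify the two geometric forms that the degeneracy can take. We prove that corners, overturning, and closed loops all occur. For fast waves we find an ending that the computations in~\cite{CVWW} did not show: the vortex rises through the surface inside a shrinking droplet.

\subsection{The wave-borne point vortex problem}

We use the formulation of~\cite{CVWW}. Units are chosen so that the depth and the relative speed at infinity both equal $1$. Gravity is then $g\ceq 1/F^2$, where $F>1$ is the Froude number. We also allow $g=0$ in Sections~\ref{sec:monotone} and~\ref{sec:overhanging}. With $\zeta=\xi+i\eta$, let
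\[
\Omega\ceq\{|\eta|<1\},\qquad \Gamma\ceq\{\eta=1\},\qquad \Gamma^+\ceq\Gamma\cap\{\xi>0\}.
\]
The fluid is the image of $\{0<\eta<1\}$ under a holomorphic map $f$ on $\Omega$, and $\mathscr S\ceq f(\Gamma)$ is the free surface. We ask that $f_\zeta\in C^{2+\alpha}(\ol\Omega)$ for some $\alpha\in(0,1)$, that $f_\zeta$ have no zeros in $\ol\Omega$, and that
\begin{equation}\label{sym}
f(-\zeta)=-f(\zeta),\qquad f(\bar\zeta)=\ol{f(\zeta)},\qquad f_\zeta\to1\ \text{ as }|\zeta|\to\infty .
\end{equation}
A vortex of strength $\gamma$ at $f(i\beta)$, where $|\beta|<1$, and its mirror image produce the complex velocity $W_\zeta/f_\zeta$, with
\[
W_\zeta=1+\frac\gamma2\,\frac{\sin\pi\beta}{\cosh\pi\zeta-\cos\pi\beta}.
\]
Put $w\ceq\im f-\eta$, and let $q\ceq|W_\zeta/f_\zeta|$ be the speed on $\Gamma$. The Bernoulli condition and the Helmholtz--Kirchhoff condition for equilibrium of the vortex are
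\begin{subequations}\label{problem}
\begin{gather}
q^2+2gw=1\quad\text{on }\Gamma,\label{bernoulli}\\
1+\frac\gamma4\cot\pi\beta=\frac{\gamma}{4\pi i}\,\frac{f_{\zeta\zeta}(i\beta)}{f_\zeta(i\beta)}.\label{HK}
\end{gather}
\end{subequations}
For irrotational waves, $\gamma=\beta=0$ and~\eqref{HK} is dropped.

A \emph{monotone wave} is a solution of~\eqref{sym}--\eqref{problem} with $w_\xi\le0$ on $\Gamma^+$ and with either $\gamma\beta<0$ or $\gamma=\beta=0$. It is \emph{overhanging} if $\re f_\zeta<0$ somewhere on $\Gamma$. The curve $\Curve=\{(f(s),\gamma(s),\beta(s)):s\in\R\}$ of~\cite{CVWW} consists of monotone waves with a fixed $F$, and starts from the uniform flow at $s=0$. Either it is a closed loop or
\begin{equation}\label{blowup}
\limsup_{s\to\infty}\Big(\sup_\Gamma\big(|f_\zeta(s)|+|f_\zeta(s)|^{-1}\big)+|\gamma(s)|\Big)=\infty;
\end{equation}
see Theorem~\ref{thm:cvww}.

Two kinds of limit will appear. An \emph{extreme wave} satisfies the same conditions as a monotone wave, except that $f$ is continuous and injective on $\ol\Omega$, is smooth with $f_\zeta\ne0$ only away from $\pm i$, and has $q\to0$ at the crest. It has a \emph{Stokes corner} if $\arg f_\zeta(\xi+i)\to\mp\pi/6$ as $\xi\to0^\pm$, so that the interior angle is $120^\circ$. Monotone waves \emph{converge} to it if the parameters converge and $f_n\to f$ locally uniformly on $\ol\Omega$, with all derivatives converging locally uniformly away from $\pm i$.

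A sequence of monotone waves with fixed $F$ forms a \emph{vanishing droplet} if $|\beta_n|\to1$ and
\begin{equation}\label{droplet}
\frac{\mathscr S_n-i}{r_n}\to\R\cup\partial B_1(i),\qquad \frac{b_n-1}{r_n}\to1,\qquad\frac{|\gamma_n|}{r_n}\to2\pi,
\qquad\text{where } r_n\ceq2F^{4/3}(1-|\beta_n|)^{1/3}.
\end{equation}
Here $ib_n\ceq f_n(i|\beta_n|)$ is the position of the vortex, and the first limit is in the Hausdorff distance. The fluid is then close to a uniform stream with a disk of radius $r_n$, centered at the vortex, sitting on top of it.

\subsection{Statement of results}

Our first theorem sharpens~\cite[Theorem~1.1]{CVWW}.

\begin{theorem}[Ends of the global curve]\label{thm:main}
Let $1<F<\infty$, and let $\Curve$ be the corresponding curve.
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{main bounds} \textup{(Uniform bounds)} Every wave on $\Curve$ satisfies
\[
|f_\zeta|\ge1\ \text{ in }\ol\Omega,\qquad |\gamma|\le80\,F^{4/3}(1-|\beta|)^{1/3}.
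\]
\item\label{main alt} \textup{(Limiting behavior)} At least one of the following holds.
\begin{itemize}
\item[\textup{(L)}] $\Curve$ is a closed loop.
\item[\textup{(E)}] Along a sequence $s_n\to\infty$, the waves converge to an extreme wave with a Stokes corner. If $F^2\ge2$, the limit has $\gamma\neq0$ and $0<|\beta|<1$.
\item[\textup{(D)}] Along a sequence $s_n\to\infty$, the waves form a vanishing droplet.
\end{itemize}
\item\label{main which} \textup{(Realization)} Only \textup{(L)} occurs if $F^2\le21/20$. Only \textup{(E)} occurs if $2\le F^2\le6$. Only \textup{(D)} occurs if $F\ge30$.
\item\label{main over} \textup{(Overturning)} Every wave on $\Curve$ with $|\beta|\ge4/5$ is overhanging. If $F\ge8$, then $\Curve$ contains overhanging waves.
\end{enumerate}
\end{theorem}

By part~\ref{main which}, none of the three alternatives can be removed. The $120^\circ$ corner was conjectured in~\cite[Section~4]{CVWW} from periodic computations at $F=2$, and this value lies in our range. Such corners had also been computed by Elcrat and Miller~\cite{EM}. The possibility of a loop goes back to Ter-Krikorov~\cite{TK}, for a vortex that is held in place. We do not expect the numerical thresholds to be sharp, and we do not decide which alternative holds between the three ranges. The limits in (E) and (D) are obtained along sequences only.

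For irrotational solitary waves, the extreme wave is due to Amick and Toland~\cite{AT}. The angle at its crest was established by Amick, Fraenkel, and Toland~\cite{AFT} and by Plotnikov~\cite{Pl}. See~\cite{Va,VW} for later approaches and for distributed vorticity, and~\cite{Wa} for recent work in an annulus.

It is pointed out in~\cite{CVWW} that overturning on $\Curve$ would give overhanging waves carrying a hollow vortex, which are called cyclopean there. We can now draw this conclusion.

\begin{corollary}[Cyclopean waves]\label{cor:cyclops}
For every $F\ge8$ there are overhanging solitary gravity waves with a submerged hollow vortex.
\end{corollary}

Our second theorem is obtained by fixing $\beta$ and varying $F$.

\begin{theorem}[Overhanging waves]\label{thm:second}\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{second ext} \textup{(Extreme waves)} For each $\beta\in(0,1)$ there is an extreme wave with a Stokes corner that has this value of $\beta$, some $\gamma<0$, and some $F\in(1,\infty)$. It is overhanging if $\beta\ge4/5$.
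\item\label{second all} \textup{(Every supercritical speed)} For each $F\in(1,\infty)$ there is $\beta_F<1$ such that, for every $\beta\in(\beta_F,1)$, an overhanging monotone wave with these values of $F$ and $\beta$ exists. These waves form a vanishing droplet as $\beta\to1$.
\end{enumerate}
\end{theorem}

These waves are continued from the explicit zero-gravity solutions of Crowdy~\cite{Cr}. Whether those solutions persist for large finite $F$ was asked in~\cite{CVWW}.

Overhanging gravity waves are known for constant vorticity. Hur and Wheeler~\cite{HW} and de Carvalho~\cite{Ca} obtained periodic ones by perturbing explicit solutions. D\'avila, del Pino, Musso, and Wheeler~\cite{DDMW} constructed solitary ones shaped like a disk joined to a strip, which is the closest precedent for our droplets. All three works require gravity to be sufficiently small. Cadiot and Haziot~\cite{CH} gave a computer-assisted proof that a periodic branch overturns for one choice of gravity, depth, and vorticity. Chen, Walsh, and Wheeler~\cite{CWW} proved overturning for internal fronts. Other results on wave-borne vortices, such as~\cite{CD,DZ,SWZ}, include surface tension. To our knowledge, Theorem~\ref{thm:second} gives the first overhanging solitary gravity waves at every supercritical Froude number, and the first overhanging waves with a Stokes corner.

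\subsection{Outline of the proof and plan of the article}

In Section~\ref{sec:monotone} we write $f_\zeta=A/H$, where $A$ is explicit and accounts for the vortex, while $H$ is holomorphic, has no zeros, and has modulus $q$ on the surface. Removing singularities in this way is a classical device of Levi-Civita in free streamline theory. It leads to an equation of Nekrasov type, as in~\cite{AT}, and turns~\eqref{HK} into a scalar relation whose terms have signs. The physical pressure tends to $-\infty$ at the vortex, but a pressure built from $H$ obeys a minimum principle. The resulting explicit inequalities bound $\gamma$, give barriers that $\Curve$ cannot cross, and force overturning.

Section~\ref{sec:limits} identifies the singular limits and proves Theorem~\ref{thm:main}. Section~\ref{sec:overhanging} proves Theorem~\ref{thm:second} by degree theory. The results we quote are stated in Appendix~\ref{sec:quoted}.

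\subsection{Notation}

The problem is unchanged under $(\gamma,\beta)\mapsto(-\gamma,-\beta)$, so in the proofs we take $\beta\ge0\ge\gamma$. We write
\[
q_0\ceq q|_{\xi=0},\qquad h\ceq\im f(i)
\]
for the speed and the height at the crest. Thus $h=1+\tfrac12F^2(1-q_0^2)$ when $g>0$. The right half-plane is $\HH$, and $\Omega^+\ceq\{\xi>0,\ 0<\eta<1\}$. Functions on $\Gamma$ are regarded as functions of $\xi$ or of $t\ceq\sinh(\pi\xi/2)$, according to the letter used. Note that $d\xi=\frac2\pi(1+t^2)^{-1/2}dt$. We write $X\asymp Y$ if $X/Y$ lies between two positive constants.

\section{Monotone solitary wave-borne point vortices}\label{sec:monotone}

This section contains estimates valid for all monotone waves, whether or not they lie on $\Curve$.

\subsection{Nonlocal formulation}

Define $N\ge c>0$ and three related quantities by
\[
c\ceq\cos\frac{\pi\beta}2,\qquad N^2\ceq c^2-\frac\gamma4\sin\pi\beta,\qquad D\ceq N-c,\qquad M\ceq\frac Nc,\qquad R\ceq\frac{D^2}{\pi c}.
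\]
The variable $\chi\ceq\cosh(\pi\zeta/2)$ identifies even holomorphic functions on $\Omega$ with holomorphic functions on $\HH$. It maps $\Omega^+$ onto the first quadrant, the segment $[i,0]$ onto $[0,1]$, the point $i\beta$ to $c$, and $\xi+i$ to $it$. We have $W_\zeta=(\chi^2-N^2)/(\chi^2-c^2)$. Set
\[
G(\chi)\ceq f_\zeta(\zeta),\qquad A(\chi)\ceq\Big(\frac{\chi+N}{\chi+c}\Big)^2,\qquad H\ceq\frac AG .
\]
By~\eqref{sym}, each of these functions has a bounded holomorphic logarithm on $\HH$ that is real on $(0,\infty)$ and vanishes at infinity. On $\Gamma$ we have $W_\zeta=a$ and $A=ae^{-i\thv}$, where
\begin{equation}\label{a}
a\ceq\frac{t^2+N^2}{t^2+c^2},\qquad \thv\ceq2\arctan\frac tc-2\arctan\frac tN .
\end{equation}
Hence we may write
\[
H=qe^{i\phi},\qquad f_\zeta=\frac aq\,e^{-i\theta},\qquad\theta=\thv+\phi\qquad\text{on }\Gamma .
\]
We also need the kernel $k(\xi)\ceq\frac1\pi\log\coth(\pi|\xi|/4)$. It is an even probability density on $\R$ that decreases in $|\xi|$ and decays exponentially.

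\begin{lemma}[Nekrasov system]\label{lem:nek}
A monotone wave has $0\le\theta\le\pi$ on $\Gamma^+$ and satisfies
\begin{gather}
(q^3)_\xi=3ga\sin\theta,\label{ode}\\
\log H(\chi)=\frac2\pi\int_0^\infty\frac{\chi\log q(t)}{\chi^2+t^2}\,dt,\qquad
\frac{\chi H'(\chi)}{H(\chi)}=\frac2\pi\int_0^\infty\frac{\chi t}{\chi^2+t^2}\,d\log q(t),\label{poisson}\\
\phi(t)=\frac1\pi\int_0^\infty\log\Big|\frac{t+t'}{t-t'}\Big|\,d\log q(t'),\qquad\text{that is,}\qquad \phi=k*\frac{q_\xi}q .\label{conj}
\end{gather}
For any $f$ as in~\eqref{sym} and any $\beta>0>\gamma$, condition~\eqref{HK} is equivalent to
\begin{equation}\label{vortex}
\Lambda\ceq\frac{2c}{D}=\frac{c^2}{1-c^2}+\lambda,\qquad\text{where }\lambda\ceq\frac{cH'(c)}{H(c)}.
\end{equation}
\end{lemma}

\begin{proof}
On $\Gamma^+$ we have $0\ge w_\xi=-(a/q)\sin\theta$. Since $\theta$ is continuous and vanishes at $\xi=0$, it stays in $[0,\pi]$. Differentiating~\eqref{bernoulli} gives~\eqref{ode}.

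The first formula in~\eqref{poisson} is the Schwarz integral for the even boundary values $\log q$. Integration by parts turns it into $\log H=-\frac2\pi\int_0^\infty\arctan(t/\chi)\,d\log q$. Differentiating this gives the second formula, and taking imaginary parts gives~\eqref{conj}. The two forms of~\eqref{conj} agree because $\frac1\pi\log|(t+t')/(t-t')|=k(\xi-\xi')-k(\xi+\xi')$.

Let $\sigma\ceq\sqrt{1-c^2}/(2c)$. Since $\chi_\zeta(i\beta)=\pi i\sigma c$,
\[
\frac1{\pi i}\frac{f_{\zeta\zeta}(i\beta)}{f_\zeta(i\beta)}=\sigma\frac{cG'(c)}{G(c)}=\sigma\Big(\frac2{M+1}-1-\lambda\Big),
\qquad
\frac4\gamma+\cot\pi\beta=\sigma\Big(\frac{c^2}{1-c^2}-1-\frac4{M^2-1}\Big).
\]
Condition~\eqref{HK} says that these two quantities are equal. This is~\eqref{vortex}, because $\Lambda=2/(M-1)$.
\end{proof}

In particular, $q$ increases from $q_0$ to $1$ along $\Gamma^+$, where $\phi\ge0$. On $(0,\infty)$ the function $H$ is nondecreasing and $G$ is nonincreasing, and so $\lambda\ge0$. Since $1\le|A|\le M^2$ in $\ol\HH$,
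\begin{equation}\label{Gbounds}
q_0\le|H|\le1,\qquad 1\le|f_\zeta|\le M^2/q_0 .
\end{equation}
We will also use two identities, valid for $\xi>0$:
\begin{equation}\label{flowforce}
\int_0^1\re f_\zeta(\xi+i\eta)\,d\eta=1+w,\qquad
\int_0^1\re\frac{W_\zeta^2}{f_\zeta}(\xi+i\eta)\,d\eta=1-w+gw^2,
\end{equation}
with $w=w(\xi+i)$. The first is immediate. The second is the conservation of flow force. Both of its sides tend to $1$ as $\xi\to\infty$, and the derivative of the left side is $\im(a^2/f_\zeta)|_\Gamma=-(1-2gw)w_\xi$.

\begin{lemma}[Strict monotonicity]\label{lem:strict}
For a monotone wave other than the uniform flow, $0<\theta<\pi$ on $\Gamma^+$ and $f$ is injective on $\ol\Omega$.
\end{lemma}

\begin{proof}
Either $N>c$ or $q$ is nonconstant, so $\theta=\thv+\phi>0$ on $\Gamma^+$. In $\Omega^+$ we have $\im W_\zeta\ge0$, and $\Theta\ceq\arg W_\zeta-\arg f_\zeta$ is bounded, harmonic, and nonconstant. It equals $\theta$ on $\Gamma^+$. On the rest of the boundary it equals $0$ or $\pi$, apart from finitely many points. Hence $\Theta<\pi$ in $\Omega^+$. If $\theta=\pi$ at a point of $\Gamma^+$, the Hopf lemma gives $\Theta_\eta>0$ there. But $\Theta_\eta=q_\xi/q=0$ at that point, by~\eqref{ode}. So $\theta<\pi$.

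By the maximum principle, $f_\zeta$ maps the convex set $\ol{\Omega^+}$ into the convex cone $\{z\ne0:-\pi<\arg z\le0\}$. Its average over a segment is therefore nonzero, and $f$ is injective on $\ol{\Omega^+}$. On this set $\partial_\eta\re f=-w_\xi\ge0$, which gives $\re f\ge f(\xi)\ge\xi$ and $\im f\ge\eta$. The symmetries~\eqref{sym} now give injectivity on $\ol\Omega$.
\end{proof}

\subsection{A priori bounds}

The next lemma adapts Spielvogel's pressure argument for irrotational waves~\cite{Sp,To}, with $H$ in place of the velocity.

\begin{lemma}[Modified pressure]\label{lem:pressure}
A monotone wave satisfies $|H|^2\le1+2g(1-\im f)$ for $0\le\eta\le1$. Moreover, $0\le\phi<\pi/2$ on $\Gamma^+$, and $0\le\chi H'/H\le1$ for $\chi\in(0,\infty)$.
\end{lemma}

\begin{proof}
If $g=0$ then $H\equiv1$, so assume $g>0$. The function $\Pi\ceq1+2g(1-\im f)-|H|^2$ of $\zeta$ is superharmonic. It vanishes on $\Gamma$ and tends to $2g(1-\eta)\ge0$ as $|\xi|\to\infty$. Since $|H|$ is even in $\eta$, we have $\Pi_\eta=-2gf_\zeta<0$ on $\eta=0$. So $\Pi$ has no negative minimum on $\{0\le\eta\le1\}$, and the first claim follows.

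Consequently $\Pi_\eta\le0$ on $\Gamma$. As $\partial_\eta\log|H|=-\phi_\xi$, this reads $q^3\phi_\xi\le ga\cos\theta$. Using~\eqref{ode} and $0\le\phi\le\theta\le\pi$, we find on $\Gamma^+$ that
\[
(q\cos\phi)_\xi\ge\frac{ga}{q^2}(\sin\theta\cos\phi-\cos\theta\sin\phi)=\frac{ga}{q^2}\sin\thv\ge0 .
\]
Thus $q\cos\phi\ge q_0>0$ and $\phi<\pi/2$. It follows that $H$ maps $\HH$ into itself. The Schwarz--Pick inequality $|H'|\re\chi\le\re H$ gives the last claim.
\end{proof}

\begin{lemma}[Vortex bounds]\label{lem:vortex}
A monotone wave with $\beta>0$ satisfies
\begin{gather}
2c(1-c^2)\le D\le\frac{2(1-c^2)}c,\qquad M\le\frac2{c^2},\qquad|\gamma|\le\frac{8\sqrt{1-c^2}}{c^3},\label{D}\\
\lambda\ge\frac{gR}2\,\frac{1+3c}{(1+c)^3},\qquad R=\frac{4c}{\pi\Lambda^2},\qquad g^2R^3\le32(1-\beta).\label{R}
\end{gather}
If $g>0$, then also $|\gamma|\le80F^{4/3}(1-\beta)^{1/3}$.
\end{lemma}

\begin{proof}
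By definition,
\begin{equation}\label{gamma}
|\gamma|=\frac{2(N^2-c^2)}{c\sqrt{1-c^2}}=\frac{2\pi R(1+\Lambda)}{\sqrt{1-c^2}} .
\end{equation}
So~\eqref{D} follows from~\eqref{vortex} and $0\le\lambda\le1$.

The residue theorem for $\chi G(\chi)/((\chi^2-c^2)(\chi^2-1))$ on $\HH$ gives
\[
\frac{G(c)-G(1)}{1-c^2}=\frac2\pi\int_0^\infty\frac{t\,|w_\xi|}{(c^2+t^2)(1+t^2)}\,dt .
\]
Also $d\log q=gq^{-2}|w_\xi|\,d\xi\ge\frac{2g}\pi|w_\xi|(1+t^2)^{-1}dt$. Hence~\eqref{poisson} yields
\[
\lambda\ge\frac{2gc}{\pi}\,\frac{G(c)-G(1)}{1-c^2}.
\]
Because $H(c)\le H(1)\le1$ and $A=(1+D/(\chi+c))^2$,
\[
G(c)-G(1)\ge A(c)-A(1)\ge D^2\Big(\frac1{4c^2}-\frac1{(1+c)^2}\Big)=\frac{D^2(1-c)(1+3c)}{4c^2(1+c)^2}.
\]
This proves the first part of~\eqref{R}. The second part is a restatement of the definitions. The function $(1+3c)/(1+c)^3$ decreases to $1/2$ on $[0,1]$, so $\Lambda\ge gR/4$. Therefore $g^2R^3\le64c/\pi\le32(1-\beta)$.

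If $c\le1/2$, then $\Lambda\le4/3$, and~\eqref{gamma} gives $|\gamma|\le17R\le55F^{4/3}(1-\beta)^{1/3}$. If $c\ge1/2$, then $1-\beta\ge1/3$, and~\eqref{D} gives $|\gamma|\le32\sqrt3<80\cdot3^{-1/3}$.
\end{proof}

The height of the wave is controlled by the explicit quantity
\[
I\ceq\int_0^1A\big(\cos\tfrac{\pi\eta}2\big)\,d\eta=1+2DJ_1+D^2J_2,\qquad J_m\ceq\int_0^1\frac{d\eta}{(c+\cos\frac{\pi\eta}2)^m}.
\]
For $c<1$, elementary integration gives
\begin{equation}\label{J}
J_1=\frac2\pi\frac{\operatorname{arccosh}(1/c)}{\sqrt{1-c^2}},\qquad
cJ_1+(1-c^2)J_2=\int_0^1\frac{1+c\cos\frac{\pi\eta}2}{(c+\cos\frac{\pi\eta}2)^2}\,d\eta=\frac2{\pi c}.
\end{equation}
In particular $J_2\le2/(\pi c)$. By Minkowski's inequality,
\begin{equation}\label{IR}
1+D/2\le\sqrt I\le1+\sqrt{2R}.
\end{equation}

\begin{lemma}[Height]\label{lem:height}
A monotone wave with $g>0$ satisfies $q_0h\le I\le1+F^2/3$. Consequently
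\begin{equation}\label{gap}
(1-q_0)\big(q_0(1+q_0)-2g\big)\le2g(I-1).
\end{equation}
\end{lemma}

\begin{proof}
Substituting $y=\im f(i\eta)$ gives $I=\int_0^hH\,dy$. The lower bound follows from $H\ge q_0$, and~\eqref{gap} is a rearrangement of it. For the upper bound, use $H\le1$ for $y\le1$ and $H\le\sqrt{1+2g(1-y)}$ for $y\ge1$.
\end{proof}

\subsection{Barriers and overturning}

We now exhibit values of $\beta$ and $q_0$ that a connected family of waves cannot cross.

\begin{lemma}[Barriers]\label{lem:barrier}
A monotone wave with $F^2\le6$ has $\beta\ne2/3$. A monotone wave with $30\le F<\infty$ has $q_0\ne3/5$.
\end{lemma}

\begin{proof}
If $\beta=2/3$, then $c=1/2$ and $D\ge3/4$. By~\eqref{J}, $J_1=\frac4{\pi\sqrt3}\log(2+\sqrt3)\in(0.96,0.97)$ and $J_2>1.05$. Lemma~\ref{lem:height} gives
\[
F^2\ge3(I-1)>3\big(\tfrac32\cdot0.96+\tfrac9{16}\cdot1.05\big)>6 .
\]

Next suppose that $q_0=3/5$. Lemma~\ref{lem:height} gives
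\begin{equation}\label{35}
I\ge0.6+0.192F^2 .
\end{equation}
If $F\ge30$, then~\eqref{IR} yields $\sqrt{2R}\ge0.438F-1\ge0.4F$. So $gR\ge0.08$ and $R\ge72$. Since $\Lambda\ge c^2$, we have $R\le4/(\pi c^3)$, and hence $c<0.3$. Now~\eqref{R} gives $\lambda\ge0.04\cdot0.86>1/30$. Therefore
\[
R\le\frac4\pi\max_{x>0}\frac{x}{(x^2+\lambda)^2}=\frac{3\sqrt3}{4\pi}\lambda^{-3/2}<68,
\]
which is a contradiction.
\end{proof}

\begin{lemma}[Overturning criterion]\label{lem:over}
A monotone wave that is not overhanging has $\beta<4/5$ and $I<12.4$.
\end{lemma}

\begin{proof}
We may assume $\beta>0$. By hypothesis, $\thv\le\theta\le\pi/2$ on $\Gamma^+$. The maximum of $\thv$ is $2\arcsin\frac{M-1}{M+1}$, so $M\le M_1\ceq3+2\sqrt2$. Moreover $G$ maps $\HH$ into itself, and the Schwarz--Pick inequality gives
\[
1\ge-\frac{cG'(c)}{G(c)}=1+\lambda-\frac2{M+1}.
\]
With~\eqref{vortex}, this yields $c^2/(1-c^2)\ge4/(M^2-1)$. Hence
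\[
\tan^2\frac{\pi\beta}2\le\frac{M_1^2-1}4=4+3\sqrt2<5+2\sqrt5=\tan^2\frac{2\pi}5 ,
\]
and so $\beta<4/5$.

When $D=2(1-c^2)/c$, formula~\eqref{J} shows that $I$ equals $I_*(c)\ceq1+8(1-c^2)/(\pi c^3)$. Let $c_1\ceq(1-1/\sqrt2)^{1/2}$, which is the value of $c$ at which this choice of $D$ gives $M=M_1$. If $c\ge c_1$, then $I\le I_*(c)\le I_*(c_1)$ by~\eqref{D}. If $c\le c_1$, then again $I\le I_*(c_1)$, because $(\chi+Mc)/(\chi+c)$ increases with both $M$ and $c$. Finally, $I_*(c_1)<12.4$.
\end{proof}

\subsection{Near-critical waves}

The following is a quantitative relative of the bound $F>1$ for irrotational solitary waves~\cite{AT,Mc}.

\begin{lemma}[Near-critical estimate]\label{lem:critical}
For a monotone wave with $1<F<\infty$ and any $L>0$,
\[
m\ceq\int_0^L\Big(\log\frac aq-w\Big)\Big|_\Gamma d\xi\le\frac{F^2-1}2\sqrt{\log h}.
\]
The integrand is bounded below by $-\varepsilon$, where $\varepsilon\ceq(F^2-1)^2/4$.
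\end{lemma}

\begin{proof}
The last claim holds because $a\ge1$ and $\log(1/q)\ge gw+g^2w^2$. Let $\tau\ceq\log|f_\zeta|\ge0$ and
\[
E(\xi)\ceq\int_0^1(1-\eta)(\tau-w)(\xi+i\eta)\,d\eta .
\]
Both $\tau$ and $w$ are harmonic, and $\tau_\eta=w=0$ on $\eta=0$. Integrating by parts,
\[
-E''=\big(f_\zeta-1-\log f_\zeta\big)\big|_{\eta=0}+(\tau-w)\big|_\Gamma\ge\Big(\log\frac aq-w\Big)\Big|_\Gamma .
\]
Assume $m>0$. Since $E'(0)=0$, we get $-E'(L+x)\ge m-\varepsilon x$ for $x\ge0$. So $E(L)-E(L+m/\varepsilon)\ge m^2/(2\varepsilon)$.

On the other hand, $w_\xi\le0$ and $\tau_\xi\le0$ in $\Omega^+$. Both signs follow from the maximum principle, the second because $a/q$ is nonincreasing on $\Gamma^+$. As $\tau(i\eta)$ is nondecreasing in $\eta$, the inequalities of Chebyshev and Jensen give
\[
E(L)-E(L+m/\varepsilon)\le\int_0^1(1-\eta)\tau(i\eta)\,d\eta\le\frac12\int_0^1\tau(i\eta)\,d\eta\le\frac12\log h .
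\]
Thus $m^2\le\varepsilon\log h$.
\end{proof}

\begin{corollary}[No stagnation]\label{cor:nostag}
Fix $F$ with $1<F^2\le21/20$. Then $q_0$ has a positive lower bound over all monotone waves with $\beta<2/3$.
\end{corollary}

\begin{proof}
Lemma~\ref{lem:height} gives $I\le1.35$, so $D<1/3$ by~\eqref{IR}. Since $c>1/2$ and $2c(1-c^2)\le D$, we have $c>0.9$. Hence $a\le M^2<2$, and $q^2q_\xi\le2$ by~\eqref{ode}.

On $\Gamma$, the quantity $\Psi\ceq\log(1/q)-w$ is a convex function of $w$ that vanishes, with negative slope, at $w=0$. It is therefore positive exactly on an interval $|\xi|<L$, which is nonempty when $q_0$ is small. As $h\le1.525$, Lemma~\ref{lem:critical} gives
\[
0.017>\int_0^L\Psi\,d\xi\ge\frac12\int_{q_0}^1\Big(\log\frac1q-\frac{F^2}2(1-q^2)\Big)q^2\,dq .
\]
As $q_0\to0$ the right side tends to $\frac1{18}-\frac{F^2}{30}>0.02$. So $q_0$ cannot be arbitrarily small.
\end{proof}

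\section{Limiting solitary wave-borne point vortices}\label{sec:limits}

We now consider sequences of monotone waves, whose associated quantities carry a subscript $n$.

\subsection{Precompactness}

The last step of the next proof is the flow force argument for the irrotational bound $F^2<2$; see~\cite{St,KP}.

\begin{lemma}[Compactness]\label{lem:compact}
Suppose that $g_n\to g\in(0,1)$ and $c_n\to c\in[0,1]$. Along a subsequence, $N_n\to N$ and $q_n\to q$ uniformly on $\R$, where $q\to1$ at infinity. If $c\in\{0,1\}$ and $g\le1/2$, then $q\equiv1$.
\end{lemma}

\begin{proof}
By~\eqref{R}, $D_n^2=\pi c_nR_n=O(c_n)$, so we may assume $N_n\to N$. This bound and~\eqref{D} show that $N=c$ when $c\in\{0,1\}$. If $c>0$, the $a_n$ are uniformly bounded. If $c=0$, then
\[
\int_0^\infty(a_n-1)\,d\xi\le\frac{N_n^2-c_n^2}{c_n}\le\frac{|\gamma_n|}2\to0
\]
by Lemma~\ref{lem:vortex}. In both cases the $q_n^3$ are equicontinuous by~\eqref{ode}. So a subsequence of $q_n$ converges locally uniformly to an even function $q$, nondecreasing for $\xi>0$. Put $w\ceq(1-q^2)/(2g)$ on $\Gamma$.

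The heights $h_n$ are bounded. Since $G_n\ge G_n(1)$ on $[0,1]$, we have $H_n(1)\ge1/G_n(1)\ge1/h_n$. By Lemma~\ref{lem:pressure}, $H_n(t)\ge\min(t,1)/h_n$ for $t>0$. Formula~\eqref{poisson} and the monotonicity of $q_n$ give $\log H_n(t)\le\frac12\log q_n(t)$. Hence $q_n(t)\ge h_n^{-2}t^2/(1+t^2)$, and then~\eqref{poisson} gives
\[
h_n^{-2}\Big|\frac\chi{\chi+1}\Big|^2\le|H_n(\chi)|\le1 .
\]
By dominated convergence, $H_n$ converges locally uniformly in $\HH$ to the function $H$ defined from $q$ by the first formula in~\eqref{poisson}. For $\xi>0$ we have $|\chi|^2\ge t^2$ and $|\chi^2-c_n^2|\ge t^2$ on the segment $[\xi,\xi+i]$. So both identities~\eqref{flowforce} pass to the limit, with $f_\zeta=A/H$.

Let $\xi\to\infty$ in these identities, and call the limiting values $q_\infty$ and $w_\infty$. Since $H\to q_\infty$ on each line $\eta=\text{const}\in[0,1)$, we get
\[
\frac1{q_\infty}=1+w_\infty,\qquad q_\infty=1-w_\infty+gw_\infty^2,\qquad q_\infty^2=1-2gw_\infty .
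\]
If $w_\infty>0$, the first two equations give $g(1+w_\infty)=1$, while the first and third give $2g(1+w_\infty)^2=2+w_\infty$. These are incompatible. So $q_\infty=1$, and by monotonicity $q_n\to q$ uniformly.

Finally let $c\in\{0,1\}$, so that $A=W_\zeta=1$ in the limit, and suppose $w_0\ceq w|_{\xi=0}>0$. Then $H$ is nonconstant. Letting $\xi\to0^+$ in the second identity, and applying Fatou's lemma to $h_n\ge\int_0^1H_n^{-1}d\eta$, we find on the segment $[0,i]$ that
\[
\int_0^1H\,d\eta=1-w_0+gw_0^2,\qquad\int_0^1\frac{d\eta}H\le1+w_0 .
\]
By the Cauchy--Schwarz inequality, $1<(1+w_0)(1-w_0+gw_0^2)$. Thus $1<g(1+w_0)\le g+\frac12$, and $g>1/2$.
\end{proof}

\subsection{Extreme waves}

The lower bound in the first step below is of a type familiar from the irrotational theory~\cite{To}. The angle is then found from an integral inequality, in the spirit of~\cite{AFT}.

\begin{proposition}[Stokes corner]\label{prop:extreme}
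Suppose that $g_n\to g\in(0,1)$, $c_n\to c>0$, and $q_{0,n}\to0$. Then a subsequence converges to an extreme wave with a Stokes corner. The limit has $\gamma\ne0$ if $c<1$, and it is overhanging if $\beta\ge4/5$.
\end{proposition}

\begin{proof}
\emph{Step 1: a lower bound for the speed.} Consider any monotone wave, and write $Q\ceq q^3$. For $0<t\le\pi c/8$ we have $\thv\le\pi/4$, so $\theta\le3\pi/4$ by Lemma~\ref{lem:pressure}. Then $\sin\theta\ge\phi/4$, and~\eqref{ode} gives $dQ/dt\ge g\phi/3$. Fix such a $t$ and let $\Delta\ceq Q(t)-Q(t/2)$. It is positive for a nontrivial wave with $g>0$, by Lemma~\ref{lem:strict}. The logarithm in~\eqref{conj} exceeds $1$ when both of its arguments lie in $[t/2,t]$. So $\phi\ge\Delta/(3\pi Q(t))$ on that interval. Integrating, $\Delta\ge gt\Delta/(18\pi Q(t))$, that is,
\begin{equation}\label{lower}
q(t)^3\ge\frac{gt}{18\pi}\qquad\text{for }0<t\le\frac{\pi c}8 .
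\end{equation}

\emph{Step 2: convergence.} Take the subsequence from Lemma~\ref{lem:compact}. Then $\gamma_n$ converges, by~\eqref{gamma} if $c<1$ and by~\eqref{D} if $c=1$. By~\eqref{lower}, \eqref{ode}, and~\eqref{poisson}, there is a constant $C$ independent of $n$ with
\begin{equation}\label{mu}
0\le\mu_n\ceq t\,\partial_t\log q_n\le C,\qquad|H_n(\chi)|\ge C^{-1}\Big|\frac\chi{\chi+1}\Big|^{1/3}.
\end{equation}
Thus $\partial_\zeta f_n=O(|\zeta\mp i|^{-1/3})$ near $\pm i$, and the $f_n$ are locally equicontinuous on $\ol\Omega$. Outside any fixed neighborhood of $\pm i$, the functions $\log H_n$ are uniformly bounded and their real parts have uniformly Lipschitz boundary values. Using Schauder estimates and~\eqref{ode} alternately, we bound all their $\zeta$-derivatives there.

So $f_n$ converges in the required sense to a map $f$ with $f_\zeta=A/H$. The same derivative bounds and $q_\infty=1$ show that $f_\zeta\to1$ uniformly at infinity. The equations~\eqref{sym}, \eqref{problem}, and~\eqref{ode}--\eqref{vortex} pass to the limit; for the integrals against $d\log q$ we use~\eqref{mu}. So do the inequalities $0\le\theta\le\pi$ and $0\le\phi\le\pi/2$, and~\eqref{D}, which gives $\gamma\ne0$ when $c<1$.

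The proofs of Lemmas~\ref{lem:strict} and~\ref{lem:over} apply to $f$ without change. They use the maximum principle only for bounded harmonic functions, which permits exceptional points at $\pm i$, and $f_\zeta$ is integrable along segments. Hence $f$ is an extreme wave, and it is overhanging if $\beta\ge4/5$.

\emph{Step 3: the angle.} Since $q_0=0$, \eqref{ode} and~\eqref{lower} give $q^3\asymp t/\sqrt{1+t^2}$ for $t>0$. With $K\ceq6gM^2/\pi$, define
\[
P(\chi)\ceq\frac{H(\chi)}{(K\chi/2)^{1/3}},\qquad P(it)=pe^{i\psi},\qquad\psi\ceq\phi-\frac\pi6 .
\]
By~\eqref{poisson}, $P$ and $1/P$ are bounded for $|\chi|\le1$. Since $q^3=Ktp^3/2$ and $\theta=\phi+O(t)$, equation~\eqref{ode} becomes
\begin{equation}\label{p}
p^3+3p^2\,t\partial_tp=\cos\psi+\sqrt3\sin\psi+O(t).
\end{equation}
Write $\langle u\rangle\ceq\int_\epsilon^1u\,dt/t$, and let $O(1)$ denote quantities bounded as $\epsilon\to0$. Cauchy's theorem for $P^{\pm1}d\chi/\chi$ on a quarter annulus gives $\langle P(it)^{\pm1}\rangle=\langle P(t)^{\pm1}\rangle+O(1)$. As $P(t)>0$ and $P(t)+1/P(t)\ge2$, this implies
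\[
\langle p^{\pm1}\sin\psi\rangle=O(1),\qquad\langle2-(p+p^{-1})\cos\psi\rangle\le O(1).
\]
Multiply~\eqref{p} by $p$ and by $1/p$, and integrate. The derivative terms contribute $O(1)$, so
\[
\langle p^4-p\cos\psi\rangle=O(1),\qquad\langle p^2-p^{-1}\cos\psi\rangle=O(1).
\]
In particular, $\langle2-p^4-p^2\rangle\le O(1)$. Now
\[
(p^2-1)^2+|pe^{i\psi}-1|^2=2(p^4-p\cos\psi)+(2-p^4-p^2),
\]
and therefore $\int_0^1|P(it)-1|^2\,dt/t<\infty$.

By~\eqref{mu}, $\log p$ is a Lipschitz function of $\log t$. By~\eqref{conj}, $\phi$ is the convolution in the variable $\log t$ of the bounded function $\mu$ with an integrable kernel, so it is uniformly continuous in that variable. Hence $P(it)\to1$ as $t\to0^+$. Thus $\psi\to0$ and $\theta\to\pi/6$.
\end{proof}

\subsection{Vanishing droplets}

\begin{proposition}[Droplet asymptotics]\label{prop:droplet}
Fix $F\in(1,\infty)$. A sequence of monotone waves with $c_n\to0$ and $q_{0,n}\to1$ forms a vanishing droplet.
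\end{proposition}

\begin{proof}
We drop the index $n$. Constants may depend on $F$.

\emph{Step 1: scales.} By~\eqref{R}, $R=O(c^{1/3})$, and so $D=O(c^{2/3})$. Since $J_1=O(\log(1/c))$ and $D^2J_2\le2R$, we have $I-1=O(c^{1/3})$. As $g<1$ and $q_0\to1$, \eqref{gap} gives $1-q_0=O(c^{1/3})$. By~\eqref{poisson}, $\lambda\le\frac1\pi\log(1/q_0)$, so $\Lambda=O(c^{1/3})$. Then $R=4c/(\pi\Lambda^2)$ is also bounded below by a multiple of $c^{1/3}$. In summary,
\[
c\asymp R^3,\qquad D\asymp N\asymp R^2,\qquad1-q_0=O(R).
\]

\emph{Step 2: $H$ is nearly constant.} For $t>0$ we have $t(a-1)\le N^2/(2c)=O(R)$ and $t\thv\le2D$. By~\eqref{ode},
\[
\mu=t\,\partial_t\log q\le\frac{2g}{\pi q_0^3}\big(t(a-1)+t\thv+\phi\big)\le\frac{2g}{\pi q_0^3}\sup\phi+O(R).
\]
Since $\int_0^\infty\log|\frac{1+x}{1-x}|\frac{dx}x=\frac{\pi^2}2$, formula~\eqref{conj} gives $\sup\phi\le\frac\pi2\sup\mu$. As $g/q_0^3\to g<1$, we conclude that $\sup\phi=O(R)$. Hence $H=1+O(R)$ uniformly in $\ol\HH$.

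\emph{Step 3: the surface away from the crest.} Let $\xi_1\ceq\sqrt R$ and $\nu\ceq q_\xi/q$. For $\xi\ge\xi_1$ we have $a=1+o(1)$, so $\nu\le(g+o(1))(\thv+\phi)$ there. From $\thv\le2D/t$ we get $\int_{\xi_1}^\infty\thv\,d\xi=O(D\log(1/R))=o(R)$. By~\eqref{conj},
\[
\int_0^\infty\phi\,d\xi=\int_0^\infty\Big(\int_{-\xi}^\xi k\Big)\nu(\xi)\,d\xi\le o(1)\log\frac1{q_0}+\int_{\xi_1}^\infty\nu\,d\xi .
\]
Since $g<1$, these estimates give $\int_{\xi_1}^\infty\nu\,d\xi=o(R)$. So $w=o(R)$ uniformly on $\Gamma\cap\{\xi\ge\xi_1\}$.

\emph{Step 4: the surface near the crest.} On $\Gamma$,
\[
f_\zeta=\Big(1+\frac{2D}{c+it}+\frac{D^2}{(c+it)^2}\Big)(1+O(R)).
\]
Integrate from $0$ to $\xi\le\xi_1$. The factor $O(R)$ contributes $O(R)\int_0^{\xi_1}a\,d\xi=O(R^{3/2})$. The second term contributes $O(D\log(1/c))$. Replacing $d\xi$ by $\frac2\pi dt$ in the third term costs $O(D^2)$. Therefore
\[
f(\xi+i)=ih+\xi+\frac{2Rt}{c+it}+o(R).
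\]
Comparing with Step~3 at $\xi=\xi_1$ gives $h=1+2R+o(R)$. Hence
\begin{equation}\label{shape}
\frac{f(\xi+i)-i}R=\frac\xi R+\frac{2ic}{c+it}+o(1)\qquad\text{uniformly for }0\le\xi\le\xi_1 .
\end{equation}
As $t/c$ runs from $0$ to $\infty$, the second term traces the right half of $\partial B_1(i)$. For $\xi\le R^2$ the first term is $o(1)$, and $t/c\to\infty$ at $\xi=R^2$. For $\xi\ge R^2$ we have $w=o(R)$, while $\re f$ is positive and runs continuously from $o(R)$ to $\infty$. So $(\mathscr S-i)/R\to\R\cup\partial B_1(i)$ in the Hausdorff distance.

\emph{Step 5: the constants.} By Step~3 and~\eqref{shape}, $\log q=-2gRc^2/(c^2+t^2)+o(R)$ uniformly on $\Gamma$. Thus
\[
\log|H|=-2gR\,\re\frac c{\chi+c}+o(R)\qquad\text{uniformly in }\HH .
\]
The interior gradient estimate on the disk $|\chi-c|<c$ gives $\lambda=gR/2+o(R)$, and so $\Lambda\sim gR/2$. Then~\eqref{R} gives $R^3\sim16F^4c/\pi\sim8F^4(1-\beta)$, that is, $R\sim r_n$. By~\eqref{gamma}, $|\gamma|\sim2\pi R$. Finally,
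\[
h-b=\int_\beta^1f_\zeta(i\eta)\,d\eta\sim\frac2\pi\int_0^c\frac{D^2}{(\chi+c)^2}\,d\chi=R,
\]
so $b-1\sim R$. This proves~\eqref{droplet}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part~\ref{main bounds} follows from~\eqref{Gbounds} and Lemma~\ref{lem:vortex}. The quantities $\beta$ and $q_0$ are continuous along $\Curve$, and equal $0$ and $1$ at $s=0$. So Lemma~\ref{lem:barrier} gives
\begin{equation}\label{trapped}
|\beta|<\tfrac23\ \text{ on }\Curve\ \text{ if }F^2\le6,\qquad q_0>\tfrac35\ \text{ on }\Curve\ \text{ if }F\ge30 .
\end{equation}

For part~\ref{main alt}, suppose that $\Curve$ is not a closed loop, so that~\eqref{blowup} holds. By part~\ref{main bounds} and the estimate $|f_\zeta|\le4/(c^4q_0)$, there are $s_n\to\infty$ with $c_nq_{0,n}\to0$. We may assume that $c_n\to c$ and that $\beta(s_n)$ does not change sign.

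If $c>0$, then $q_{0,n}\to0$, and Proposition~\ref{prop:extreme} gives an extreme wave with a Stokes corner. When $F^2\ge2$, Lemma~\ref{lem:compact} excludes $c=1$, so the limit has $\gamma\neq0$. Thus (E) holds. If $c=0$, then $F^2>6$ by~\eqref{trapped}. Lemma~\ref{lem:compact} gives $q_{0,n}\to1$ along a subsequence, and Proposition~\ref{prop:droplet} gives (D).

For part~\ref{main which}, note that (E) forces $\inf_\Curve q_0=0$ and (D) forces $\sup_\Curve|\beta|=1$. By~\eqref{trapped}, (D) fails for $F^2\le6$ and (E) fails for $F\ge30$. By~\eqref{trapped} and Corollary~\ref{cor:nostag}, (E) also fails for $F^2\le21/20$. By Theorem~\ref{thm:cvww}, (L) fails for $F^2\ge2$. In each of the three ranges exactly one alternative remains.

The first claim of part~\ref{main over} is in Lemma~\ref{lem:over}. Let $F\ge8$, and suppose that no wave on $\Curve$ is overhanging. Then $|\beta|<4/5$ and $I<12.4$ on $\Curve$. By~\eqref{35}, a wave with $q_0=3/5$ has $I>12.8$, so $q_0>3/5$ on $\Curve$. This excludes (E) and (D). Since (L) fails too, we have contradicted part~\ref{main alt}.
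\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cyclops}]
The set of $s$ at which the wave is overhanging is open and nonempty. It therefore contains a value $s_0$ to which Theorem~\ref{thm:cvww}\ref{cvww hollow} applies. For small $\rho>0$ we still have $\re f^\rho_\zeta<0$ somewhere on $\Gamma$.
\end{proof}

\section{Overhanging solitary wave-borne point vortices}\label{sec:overhanging}

In this section $\beta\in(0,1)$ is fixed and $g\in[0,1)$ is the parameter.

\subsection{Abstract operator equation}

Let $\X$ be the Banach space of odd continuous functions on $\R$ with $\|\phi\|\ceq\sup(1+\xi^2)|\phi|<\infty$, and let $\mathcal L$ be convolution with $k$. The $j$-fold convolution of $k$ with itself is a probability density with second moment $O(j)$. Since $1+\xi^2\le2(1+(\xi-\xi')^2)(1+\xi'^2)$, it follows that
\begin{equation}\label{powers}
\mathcal L^j\frac1{1+\xi^2}\le\frac{C(1+j)}{1+\xi^2}.
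\end{equation}
So $1-g\mathcal L$ is invertible on $\X$, by a Neumann series that converges locally uniformly for $g\in[0,1)$.

Given $(g,\phi,\lambda)\in[0,1)\times\X\times\R$, define $N\in(c,2/c)$ by
\[
\frac{2c}{N-c}=\frac{c^2}{1-c^2}+|\lambda| .
\]
Define $a$ and $\thv$ by~\eqref{a}, and put
\[
\theta\ceq\thv+\phi,\qquad Q(\xi)\ceq1-3g\int_\xi^\infty a\sin\theta\,d\xi',\qquad\nu\ceq\frac{ga\sin\theta}Q .
\]
On the relatively open set $\Open$ where $\inf Q>0$, consider the system
\begin{equation}\label{system}
\phi=\mathcal L\nu,\qquad\lambda=\frac2\pi\int_0^\infty\frac{ct}{c^2+t^2}\,\nu\,d\xi .
\end{equation}
Rewriting the first equation as $\phi=(1-g\mathcal L)^{-1}\mathcal L(\nu-g\phi)$ puts~\eqref{system} in the form $(\phi,\lambda)=\mathscr T(g,\phi,\lambda)$. Here $\mathscr T$ is continuous and $\mathscr T(0,\cdot,\cdot)=0$.

Let $\Open_\delta\subset\Open$ be the closed set where $g\le1-\delta$, $\|\phi\|+|\lambda|\le1/\delta$, and $Q\ge\delta$. On this set $a-1$ and $\thv$ decay exponentially and $Q-1=O(|\xi|^{-1})$, all uniformly. Hence
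\[
\nu-g\phi=g\big((a/Q-1)\sin\theta+(\sin\theta-\theta)+\thv\big)=O\big((1+|\xi|)^{-3}\big).
\]
Applying $\mathcal L$ preserves this decay and produces an equicontinuous family. So $\mathscr T(\Open_\delta)$ is precompact. By Theorem~\ref{thm:LS}, the connected component $\Kurve_\beta$ of the solution set of~\eqref{system} that contains $(0,0,0)$ is not compact.

\subsection{Monotonicity and uniform bounds}

\begin{lemma}[Monotonicity]\label{lem:K}
Every point of $\Kurve_\beta$ corresponds to a monotone wave with $q^3=Q$.
\end{lemma}

\begin{proof}
First take a solution of~\eqref{system} with $0\le\theta\le\pi$ for $\xi>0$. Then $\lambda\ge0$. Set $q\ceq Q^{1/3}$, so that $q_\xi/q=\nu$. Define $H$ by~\eqref{poisson}, define $\gamma<0$ from $N$, and let $f_\zeta\ceq A/H$ with $f(0)=0$. On $\Gamma$ we have $\arg H=\mathcal L\nu=\phi$. Since $\log q$ is Lipschitz, Schauder estimates and~\eqref{ode}, used alternately, show that $\log f_\zeta$ has bounded derivatives of all orders. It tends to $0$ at infinity because its boundary values do. Next, $w_\xi=-(a/q)\sin\theta$ and~\eqref{ode} show that $q^2+2gw$ is constant on $\Gamma$, which gives~\eqref{bernoulli}. The second equation in~\eqref{system} gives~\eqref{vortex}. So we have a monotone wave. The point $(0,0,0)$ gives $f_\zeta=A$, which is Crowdy's solution~\cite{Cr}.

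The condition that $0\le\theta\le\pi$ for $\xi>0$ is closed. It remains to show that it is open in the solution set. Suppose that it holds at one solution. There $0<\theta<\pi$ for $\xi>0$, by Lemma~\ref{lem:strict}. Choose $C$, $L$, and $\kappa<1$ such that all nearby solutions have $|\theta|<\pi$ and $ga/Q\le C$ on $\R$, and $ga/Q\le\kappa$ on $[L,\infty)$. Choose $\epsilon>0$ with $C\int_{-\epsilon}^\epsilon k<1-\kappa$. In a smaller neighborhood, $\theta>0$ on $[\epsilon,L]$.

Let $S\ceq\sup_{\xi>0}\max(-\theta,0)$. For $\xi,\xi'>0$ we have $0\le k(\xi-\xi')-k(\xi+\xi')\le k(\xi-\xi')$. Since $\theta\ge\phi=\mathcal L\nu$ for $\xi>0$,
\[
S\le\Big(C\int_{-\epsilon}^\epsilon k+\kappa\Big)S .
\]
Hence $S=0$.
\end{proof}

\begin{lemma}[Bounds on gravity]\label{lem:g}
There are constants $g_\beta<1$ and $C_\beta$ such that every monotone wave with the given $\beta$ has $g\le g_\beta$ and $1-q_0^3\le C_\beta g$.
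\end{lemma}

\begin{proof}
Lemma~\ref{lem:critical} with $L=1$ gives
\[
\int_0^1\log a\,d\xi\le\frac{(F^2-1)^2}4+\frac{F^2-1}2\sqrt{\log(1+F^2/2)} .
\]
By~\eqref{D} the left side has a positive lower bound, so $F$ is bounded away from $1$.

At $\xi=1$, the second integral in~\eqref{flowforce} is bounded in terms of $\beta$, by~\eqref{Gbounds} and~\eqref{D}. Its value is at most $1-w/2$, because $gw\le1/2$. So $w(1+i)$ is bounded, and $1-q^3\le3gw=O(g)$ at $\xi=1$. By~\eqref{ode}, $q^3$ changes by at most $3gM^2$ on $[0,1]$.
\end{proof}

\begin{lemma}[Approach to stagnation]\label{lem:stag}
The infimum of $q_0$ over $\Kurve_\beta$ is zero.
\end{lemma}

\begin{proof}
Suppose not. We show that $\Kurve_\beta$ is then compact, which is false. Take a sequence in $\Kurve_\beta$. We have $0\le\lambda_n\le1$, and we may assume $g_n\to g\le g_\beta$.

Along a subsequence, there are $L$ and $\kappa<1$ with $g_na_n/Q_n\le\kappa$ for $|\xi|\ge L$. If $g=0$, this holds because $a_n/Q_n$ is bounded. If $g>0$, it follows from Lemma~\ref{lem:compact}. Hence
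\[
|\phi_n|\le\mathcal L|\nu_n|\le\mathcal L\Big(\kappa|\phi_n|+\frac C{1+\xi^2}\Big).
\]
Iterating and using~\eqref{powers}, we find that $\|\phi_n\|$ is bounded. So the sequence lies in one set $\Open_\delta$. Since $\mathscr T(\Open_\delta)$ is precompact, a subsequence converges, and its limit belongs to $\Kurve_\beta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:second}}

\begin{proof}[Proof of Theorem~\ref{thm:second}]
By Lemma~\ref{lem:stag} there is a sequence in $\Kurve_\beta$ with $q_{0,n}\to0$. By Lemma~\ref{lem:g} we may assume $g_n\to g\in(0,1)$. Proposition~\ref{prop:extreme} now gives part~\ref{second ext}.

For part~\ref{second all}, let $g_*\in(0,1)$ be the prescribed value of $1/F^2$. Choose $q_*\in(0,1)$ with $\delta_*\ceq q_*(1+q_*)-2g_*>0$. By~\eqref{R}, every monotone wave has $(gR)^3\le32(1-\beta)$. If it also has $g\le g_*$ and $q_0\ge q_*$, then~\eqref{gap} and~\eqref{IR} give
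\begin{equation}\label{final}
\delta_*(1-q_0)\le2g(I-1)\le4gR+4\sqrt{2gR}\le C(1-\beta)^{1/6},
\end{equation}
with an absolute constant $C$. This is trivially true when $g=0$. So there is $\beta_F\in[4/5,1)$ such that, for $\beta>\beta_F$, no monotone wave has both $g\le g_*$ and $q_0=q_*$.

Fix such a $\beta$. The continuous function $\max(g-g_*,\,q_*-q_0)$ on $\Kurve_\beta$ is negative at $(0,0,0)$, and it is positive somewhere by Lemma~\ref{lem:stag}. Since $\Kurve_\beta$ is connected, the function vanishes at some point. There $g\le g_*$ and $q_0\ge q_*$. Hence $q_0>q_*$, and so $g=g_*$. This wave is overhanging by Lemma~\ref{lem:over}. By~\eqref{final}, $q_0\to1$ as $\beta\to1$, and Proposition~\ref{prop:droplet} applies.
\end{proof}

\appendix
\section{Quoted results}\label{sec:quoted}

The first result collects what we use from~\cite{CVWW}: Theorems~1.1 and~1.2, Corollaries~3.6 and~3.11, and the sign of $\gamma$ from Section~2.1, numbered as in the arXiv version. The curve is written there in terms of $(f,\kappa,\beta)$, where $\kappa=4/\gamma+\cot\pi\beta$ for $\beta\neq0$.

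\begin{theorem}[Chen, Varholm, Walsh, and Wheeler]\label{thm:cvww}
For each $F\in(1,\infty)$ there is a continuous curve $\Curve=\{(f(s),\gamma(s),\beta(s)):s\in\R\}$ of monotone waves, equal to $(\mathrm{id},0,0)$ at $s=0$, with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Either $\Curve$ is a closed loop or~\eqref{blowup} holds. It is not a closed loop if $F^2\ge2$.
\item\label{cvww hollow} For every $s_0$ outside a discrete set and all small $\rho>0$, there is a solitary gravity wave with Froude number $F$ carrying a hollow vortex of conformal radius $\rho$. Its upper surface is $f^\rho(\Gamma)$, and $f^\rho_\zeta\to f_\zeta(s_0)$ uniformly on $\Gamma$ as $\rho\to0$.
\end{enumerate}
\end{theorem}

The second is a standard form of the continuation principle of Leray and Schauder~\cite{LS}.

\begin{theorem}[Continuation]\label{thm:LS}
Let $Z$ be a Banach space, and let $\Open\subset[0,1)\times Z$ be relatively open with $(0,0)\in\Open$. Let $\mathscr T\colon\Open\to Z$ be continuous with $\mathscr T(0,\cdot)=0$, and suppose that each point of $\Open$ has a neighborhood with precompact image. Then the connected component of $\{(g,z)\in\Open:z=\mathscr T(g,z)\}$ containing $(0,0)$ is not compact.
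\end{theorem}

Indeed, the solution set is locally compact. A compact component would therefore have a bounded neighborhood, with closure in $\Open$ and precompact image, that has no solutions on its relative boundary. The degree of $\mathrm{id}-\mathscr T(g,\cdot)$ on the slices of this neighborhood is independent of $g$. But it equals $1$ at $g=0$ and $0$ for $g$ near $1$.

\end{document}
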